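\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{{\mathrm{Id}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
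\numberwithin{equation}{section}

\begin{document}

\title[Nonuniform Hyperbolicity and Anderson Localization]{Schr\"odinger Operators with Potentials Generated by Nonuniformly Hyperbolic Transformations: Positive Lyapunov Exponents and Anderson Localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrete one-dimensional Schr\"odinger operators whose potentials sample a $C^\infty$ function along the orbits of a $C^\infty$ diffeomorphism of a closed manifold. We prove a dichotomy for every ergodic measure with nonzero exponents that is an SRB measure or an equilibrium state of a H\"older function. Either the potentials are periodic, or the Lyapunov exponent is positive outside a discrete set of energies and Anderson localization holds almost surely in the whole spectrum. There is no assumption on the coupling constant, on fixed points, or on the rate of mixing. In particular, for any smooth area-preserving map of a surface and any smooth sampling function with level sets of zero area, almost every chaotic orbit generates a localized operator.
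\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A random potential, however weak, localizes a quantum particle on the line. If the numbers $V(n)$ are independent samples of a bounded nonconstant random variable, then with probability one the operator
\[
[Hu](n)=u(n+1)+u(n-1)+V(n)u(n)
\]
on $\ell^2(\Z)$ has an orthonormal basis of exponentially decaying eigenvectors \cite{CKM}. One would like to know whether deterministic chaos has the same effect. This leads to the potentials
\[
V_\omega(n)=f(T^n\omega),
\]
where $T$ is a chaotic transformation, $\omega$ is typical for an ergodic measure $\mu$, and $f$ is a sampling function.

Much is known when $T$ is uniformly hyperbolic. For the doubling map and for hyperbolic toral automorphisms at small coupling, Chulaevsky and Spencer \cite{CS} obtained positive Lyapunov exponents. Bourgain and Schlag \cite{BS} obtained localization outside small energy intervals. Avila, Damanik, and Zhang considered subshifts of finite type with a fixed point. They showed in \cite{ADZ1} that the Lyapunov exponent has a discrete zero set for every nonconstant H\"older $f$. In \cite{ADZ2} they proved large deviation estimates and localization when $f$ is in addition small or locally constant. See \cite{DKP} for large deviations of typical fiber bunched cocycles, and \cite{Ch,PWP} for recent results on special classes of sampling functions.

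Many chaotic systems, however, are only nonuniformly hyperbolic. The best known candidate is the standard map, for which Shamis and Spencer \cite{SS} bounded the averaged Lyapunov exponent of the Schr\"odinger cocycle from below at most energies. In general, all one knows about such a system is that its own Lyapunov exponents are nonzero. This implies no rate of mixing. An orbit may stay near an indifferent fixed point for a time $n$ with a probability that is only polynomially small. One therefore cannot expect the exponential large deviation estimates on which \cite{BS,ADZ2} rest.

We show that this qualitative information is enough. \emph{Let $T$ and $f$ be $C^\infty$, and let $\mu$ be a hyperbolic SRB measure or equilibrium state. Then the operators are almost surely localized in the whole spectrum, unless the potentials are periodic.} This covers every volume-preserving diffeomorphism on the set where its exponents are nonzero. It also covers the ergodic measures of maximal entropy of every surface diffeomorphism of positive entropy.

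The proof has three steps.
\begin{itemize}
\item[(i)] At a zero of the Lyapunov exponent, the invariance principle gives a relation between two periodic orbits and the holonomies connecting them. For smooth $T$ and $f$, these holonomies continue meromorphically in the energy, far beyond the region where they converge. The relation can thus be compared with the entire spectra of the two orbits. This replaces both fiber bunching and the fixed point.
\item[(ii)] At a fixed energy, Oseledets' theorem says that only finitely many dyadic scales are bad. Different scales are almost independent, so the second Borel--Cantelli lemma makes the probabilities of being bad summable. This replaces large deviation estimates.
\item[(iii)] Summability is too weak for a union bound over the eigenvalues in a box. Instead we draw one energy from the spectral measure and reveal it with increasing precision. At each scale, the part revealed so far is almost independent of the potential that is tested next.
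\end{itemize}

The use of periodic points in (i) is due to Viana \cite{V}, and the comparison of periodic spectra comes from \cite{ADZ1}. The continuation is a normal form computation in the style of Poincar\'e and Sternberg, and it is related to the meromorphic Jost functions of \cite{Si}. Step (ii) adapts the classical proof of the converse to the strong law of large numbers. Step (iii) belongs to the tradition of multiscale analysis \cite{FS}; see \cite{GK} for another localization proof from weak probability bounds.

The results are stated in Section~\ref{sec:main}. Step (i) is carried out in Section~\ref{sec:positivity}, and steps (ii) and (iii) in Section~\ref{sec:localization}. Section~\ref{sec:applications} contains the applications.

\section{The Setting and the Main Results}\label{sec:main}

\subsection{The Base Dynamical System}

Let $T$ be a homeomorphism of a compact metric space $(\Omega,d)$, and let $\mu$ be an ergodic invariant probability measure. In the main applications $\Omega$ is a closed manifold and $T$ is a diffeomorphism of class at least $C^{1+\alpha}$.

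In that case we call $\mu$ \emph{hyperbolic} if it has no atoms and no Lyapunov exponent of $DT$ vanishes. It is an \emph{SRB measure} if its conditional measures on unstable manifolds are absolutely continuous. It is an \emph{equilibrium state} of $\phi:\Omega\to\R$ if it maximizes $h_\mu(T)+\int\phi\,d\mu$ among invariant probability measures.

\subsection{Measures With a Renewal Coding}

We use the dynamics through the following structure, a form of Young's towers \cite{Y} with no condition on the tails of the return time beyond integrability.

Let $\CA$ be a finite or countable alphabet, and let $S$ be the left shift on $\Sigma=\CA^\Z$. The \emph{past} of $\sigma\in\Sigma$ is $\sigma^-=(\sigma_j)_{j<0}$, and its \emph{future} is $\sigma^+=(\sigma_j)_{j\ge0}$. We write $\sigma=\sigma^-.\sigma^+$. For a finite word $w$, let $[w]$ be the set of sequences whose future begins with $w$, and let $w^\infty=\cdots ww.ww\cdots$. Given $\tau:\CA\to\{1,2,\ldots\}$, define the \emph{renewal times} $t_j=t_j(\sigma)$ by
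\[
t_0=0,\qquad t_{j+1}-t_j=\tau(\sigma_j),\qquad t_{\pm\infty}=\pm\infty.
\]

\begin{definition}\label{d:coding}
A \emph{renewal coding} of $(\Omega,T,\mu)$ with rate $\chi>0$ consists of $\CA$, $\tau$, a map $\Theta:\Sigma\to\Omega$, and an $S$-ergodic probability measure $\nu$, such that the following hold for some $C\ge1$.
\begin{itemize}
\item[(R1)] We have $\bar\tau:=\int\tau(\sigma_0)\,d\nu<\infty$, $\Theta(S\sigma)=T^{\tau(\sigma_0)}\Theta(\sigma)$, and
\[
\mu=\frac1{\bar\tau}\int\sum_{0\le n<\tau(\sigma_0)}\delta_{T^n\Theta(\sigma)}\,d\nu(\sigma).
\]
\item[(R2)] For all words $w,w'$, we have $\nu[w]>0$ and
\[
C^{-1}\nu[w]\nu[w']\le\nu[ww']\le C\nu[w]\nu[w'].
\]
\item[(R3)] If $-\infty\le a\le0\le b\le\infty$ and $\sigma_j=\sigma'_j$ for $a\le j<b$, then
\[
d(T^n\Theta(\sigma),T^n\Theta(\sigma'))\le Ce^{-\chi\min\{n-t_a,\,t_b-n\}}\quad\text{for }t_a\le n\le t_b.
\]
\end{itemize}
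\end{definition}

By (R1), a $T$-invariant set has full $\mu$-measure if and only if it contains $\Theta(\sigma)$ for $\nu$-almost every $\sigma$. By (R2), if an event $F$ depends on the symbols with index less than $j$, and $F'$ depends on the remaining ones, then
\begin{equation}\label{e:indep}
C^{-1}\nu(F)\nu(F')\le\nu(F\cap F')\le C\nu(F)\nu(F').
\end{equation}

The next proposition assembles known results.

\begin{prop}\label{p:coding}
Let $T$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold. Let $\mu$ be an ergodic hyperbolic measure that is an SRB measure or an equilibrium state of a H\"older function $\phi$. Then $(\Omega,T,\mu)$ has a renewal coding.
\end{prop}

\begin{proof}
By Sarig \cite{S2} in dimension two and Ben Ovadia \cite{BO1} in general, there are a topological Markov shift $X$ with countably many states and a map $\hat\Theta:X\to\Omega$ with these properties.
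\begin{itemize}
\item The map intertwines the shift with $T$, and $d(\hat\Theta(x),\hat\Theta(y))\le Ce^{-\chi N}$ whenever $x_i=y_i$ for $|i|\le N$.
\item It preserves the entropy of every invariant probability measure, and it maps some ergodic measure $\hat\mu$ to $\mu$.
\item Every $x\in X$ carries an invariant splitting $E^s(x)\oplus E^u(x)$ of the tangent space at $\hat\Theta(x)$ into stable and unstable subspaces, which is H\"older continuous in $x$.
\end{itemize}

If $\mu$ is an equilibrium state of $\phi$, then $\hat\mu$ is an equilibrium state of $\hat\phi=\phi\circ\hat\Theta$. If $\mu$ is SRB, put $\hat\phi(x)=-\log|\det DT|_{E^u(x)}|$. Ruelle's inequality gives $h+\int\hat\phi\le0$ for every invariant measure on $X$, and equality holds for $\hat\mu$ by the entropy formula \cite{LS}. So $\hat\mu$ is again an equilibrium state; compare \cite{BO2}. In both cases $\hat\phi$ is bounded and H\"older, and its pressure $P$ is finite.

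Restrict to the irreducible component carrying $\hat\mu$, and fix a state $a$ in it. By \cite{BuS} (see \cite{S1} for two-sided shifts), $\hat\mu$ has the following Gibbs property. Every nonempty cylinder $[a\,x_1\cdots x_{n-1}\,a]$ has measure comparable to
\[
\exp\Big(\sum_{i=0}^{n-1}\hat\phi(S^ix)-nP\Big),
\]
for any $x$ in the cylinder, with constants depending only on $a$.

Let $\CA$ be the set of first return loops at $a$, and let $\tau$ be their length. Let $\Theta$ be concatenation followed by $\hat\Theta$, and let $\nu$ be the normalized restriction of $\hat\mu$ to $[a]$. Then (R1) is Kac's formula, (R2) follows from the Gibbs property, and (R3) follows from the first property above.
\end{proof}

\subsection{The Associated Operator Family}

For a continuous function $f:\Omega\to\R$, let
\[
[H_\omega u](n)=u(n+1)+u(n-1)+f(T^n\omega)u(n)
\]
on $\ell^2(\Z)$. Solutions of $H_\omega u=zu$ satisfy $(u(n),u(n-1))=A^z_n(\omega)(u(0),u(-1))$, where $A_n^z$, $n\in\Z$, is the cocycle generated by
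\[
A^z(\omega)=\begin{pmatrix}z-f(\omega)&-1\\1&0\end{pmatrix}.
\]
The Lyapunov exponent and its zero set are
\[
L(E)=\lim_{n\to\infty}\frac1n\int\log\|A_n^E\|\,d\mu,\qquad \CZ_f=\{E\in\R:L(E)=0\}.
\]
All spectra, and hence $\CZ_f$, are contained in $I=[-2-\|f\|_\infty,2+\|f\|_\infty]$. Put
\[
\CU=\{z\in\C:\dist(z,I)<2\},\qquad\Gamma=5+2\|f\|_\infty,
\]
so that $\|A^z(\omega)^{\pm1}\|\le\Gamma$ for $z\in\CU$. We say that \emph{the potentials are periodic} if $f\circ T^q=f$ almost everywhere for some $q\ge1$. We say that $H_\omega$ is \emph{Anderson localized} if it has pure point spectrum and all its eigenfunctions decay exponentially.

Given a renewal coding, we write $H_\sigma$ and $A^z_n(\sigma)$ for the objects attached to $\omega=\Theta(\sigma)$. We also set
\[
V_\sigma(n)=f(T^n\Theta(\sigma)),\qquad B_j^z(\sigma)=A^z_{t_j(\sigma)}(\sigma).
\]
Then $B^E$ is a log-integrable cocycle over $(S,\nu)$ with exponent $\bar\tau L(E)$.

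\subsection{The Main Results}

The first theorem concerns positivity.

\begin{theorem}\label{t:positive}
Let $T$ be a $C^r$ diffeomorphism of a closed manifold, and suppose $\mu$ has a renewal coding with rate $\chi$. Let $f\in C^r(\Omega,\R)$, where the integer $r$ satisfies
\begin{equation}\label{e:rbunch}
r\chi>2\log\Gamma.
\end{equation}
If the potentials are not periodic, then $\CZ_f$ is discrete, that is, all of its points are isolated.
\end{theorem}

For $r=1$, \eqref{e:rbunch} is a fiber bunching condition. For $C^\infty$ data it is no restriction.

The second theorem deduces localization from positivity alone. It needs neither smoothness nor uniformity in the energy.

\begin{theorem}\label{t:localization}
Suppose $(\Omega,T,\mu)$ has a renewal coding and $f$ is H\"older continuous. Then for $\mu$-almost every $\omega$, the spectral measures of $H_\omega$ are pure point on $\{E:L(E)>0\}$. Moreover, every eigenfunction $u$ with eigenvalue $E$ in this set satisfies
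\begin{equation}\label{e:rate}
\lim_{|n|\to\infty}\frac1{|n|}\log\big(|u(n)|+|u(n-1)|\big)=-L(E).
\end{equation}
\end{theorem}

Together they give our main result.

\begin{theorem}\label{t:main}
Let $T$ be a $C^\infty$ diffeomorphism of a closed manifold. Let $\mu$ be an ergodic hyperbolic measure that is an SRB measure or an equilibrium state of a H\"older function. For every $f\in C^\infty(\Omega,\R)$, exactly one of the following holds.
\begin{itemize}
\item[(a)] The potentials are periodic.
\item[(b)] The set $\CZ_f$ is discrete, and for $\mu$-almost every $\omega$ the operator $H_\omega$ is Anderson localized, with decay rates given by \eqref{e:rate}.
\end{itemize}
\end{theorem}

Alternative (a) is unaffected if $f$ is replaced by $\lambda f$ with $\lambda\ne0$. So (b) holds at every nonzero coupling as soon as it holds at one.

\begin{coro}\label{c:volume}
Let $T$ be a volume-preserving $C^\infty$ diffeomorphism of a closed manifold. Let $f$ be a $C^\infty$ function whose level sets have zero volume. Then $H_\omega$ is Anderson localized for Lebesgue almost every $\omega$ at which no Lyapunov exponent of $DT$ vanishes.
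\end{coro}

Every closed manifold of dimension at least two carries such a diffeomorphism whose exponents are nonzero almost everywhere \cite{Ka,DP}.

\begin{coro}\label{c:standard}
Let $T(x,y)=(2x-y+k\sin2\pi x,\,x)$ be the standard map of $(\R/\Z)^2$, with any $k\in\R$. Let $f(x,y)=\lambda\cos2\pi x$, with any $\lambda\neq0$. Then $H_\omega$ is Anderson localized for Lebesgue almost every $\omega$ at which $DT$ has a positive exponent. If $T$ has positive topological entropy, then $H_\omega$ is also almost surely Anderson localized for every ergodic measure of maximal entropy.
\end{coro}

For $\lambda=-2\pi k$, the equation $H_\omega u=2u$ is the linearization of the standard map. In this case the corollary describes the phonons of chaotic configurations of the Frenkel--Kontorova chain.

\begin{remark}\label{r:sft}
Theorem~\ref{t:localization} also applies to the subshifts of finite type and measures of bounded distortion considered in \cite{ADZ2}. The first return loops at any symbol form a renewal coding. Combined with \cite[Theorem~1.1]{ADZ1}, it gives the spectral localization results of \cite{ADZ2} for these subshifts, without assuming that $f$ is small or locally constant.
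\end{remark}

\begin{remark}
We do not prove dynamical localization, and we say nothing about measures with a zero exponent. Nor do we address whether the chaotic region of the standard map has positive area. Measures of maximal entropy, on the other hand, exist for every $C^\infty$ map \cite{N}.
\end{remark}

\section{Positivity of the Lyapunov Exponent -- Proof of Theorem~\ref{t:positive}}\label{sec:positivity}

In this section $f$ is Lipschitz, so (R3) holds with the same $\chi$ for $|V_\sigma(n)-V_{\sigma'}(n)|$. We set $\e=\chi/4$. When the energy $E\in I$ is fixed, we drop it from the notation.

\subsection{Stable and Unstable Holonomies}

Call $\sigma$ \emph{forward tame} with constant $M$ if $\|A_n(\sigma)\|\le Me^{\e n}$ for all $n\ge0$. Define \emph{backward tame} in the same way with $A_{-n}$.

Suppose $\sigma$ is forward tame with constant $M$, and $\sigma'$ has the same future. By (R3), the matrices $G_n=A_n(\sigma')^{-1}A_n(\sigma)$ satisfy
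\[
G_{n+1}=G_n\big(\id+O(M^2e^{(2\e-\chi)n})\big).
\]
Hence the \emph{stable holonomy}
\[
H^s_{\sigma,\sigma'}=\lim_{n\to\infty}A_n(\sigma')^{-1}A_n(\sigma)
\]
exists. Its norm and the rate of convergence are controlled by $M$ alone. Also, $\sigma'$ is forward tame with a constant depending only on $M$. For sequences with the same tame future we have
\begin{equation}\label{e:hol}
H^s_{\sigma',\sigma''}H^s_{\sigma,\sigma'}=H^s_{\sigma,\sigma''},\qquad
B_j(\sigma')H^s_{\sigma,\sigma'}=H^s_{S^j\sigma,S^j\sigma'}B_j(\sigma)\quad(j\ge0).
\end{equation}
By uniform convergence, $H^s_{\sigma,\sigma'}$ is continuous in $(\sigma,\sigma')$, for the product topology, as long as $M$ stays bounded.

The \emph{unstable holonomy} $H^u_{\sigma,\sigma'}=\lim A_{-n}(\sigma')^{-1}A_{-n}(\sigma)$ is defined for backward tame sequences with the same past. It has the analogous properties.

\subsection{Periodic Words}

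For a word $w=w_0\cdots w_{j-1}$, put $q(w)=\sum_i\tau(w_i)$. The potential $V_{w^\infty}$ has period $q(w)$. Let $\Lambda_w(z)=A^z_{q(w)}(w^\infty)$. The spectrum of $H_{w^\infty}$ is
\[
\mathrm{sp}(w)=\{E\in\R:|\tr\Lambda_w(E)|\le2\},
\]
a finite union of nondegenerate intervals. We call $w$ \emph{tame at $E$} if the spectral radius of $\Lambda_w(E)$ is less than $e^{\e q(w)}$. This is an open condition on $E$, and it makes $w^\infty$ forward and backward tame.

We need the following classical fact. The short proof uses the ``magic formula'' of \cite{DKS}.

\begin{lemma}\label{l:period}
Suppose two periodic potentials $V,V'$ have the same spectrum. If $V$ has period $q$, then so does $V'$.
\end{lemma}

\begin{proof}
Both operators have the same density of states measure $dN$, namely the equilibrium measure of their spectrum. Let $\mathcal D$ be the trace of the transfer matrix of $V$ over $q$ steps. It is a monic polynomial of degree $q$, and it maps $dN$ to the arcsine law on $[-2,2]$. Thus $\int\mathcal D^2\,dN=2$.

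Let $H'$ be the operator with potential $V'$, and put $Y=\mathcal D(H')$. Then $Y(n,n\pm q)=1$, while the average over $n$ of $\sum_mY(n,m)^2$ equals $\int\mathcal D^2\,dN=2$. So all other entries of $Y$ vanish. Since $H'$ commutes with $Y$, it follows that $V'(n+q)=V'(n)$.
\end{proof}

\begin{lemma}\label{l:words}
{\rm(a)} Let $w$ be tame at $E$, and let $\zeta$ be forward tame. Then all sequences with future $w^k\zeta^+$, $k\ge0$, are forward tame with a common constant. The analogous statement holds for pasts $\zeta^-w^k$.

{\rm(b)} If $L(E)=0$ and the potentials are not periodic, then there are words $w,w'$, both tame at $E$, with $\mathrm{sp}(w)\ne\mathrm{sp}(w')$.
\end{lemma}

\begin{proof}
(a) Let $\sigma$ have future $w^k\zeta^+$, and put $q=q(w)$. The transfer matrices of $w^\infty$ over any interval of length $n$ are bounded by $C_we^{\e n}$. By (R3), the sum of $|V_\sigma(n)-V_{w^\infty}(n)|$ over $0\le n\le kq$ is bounded independently of $k$. Duhamel's formula and Gronwall's inequality therefore give $\|A_n(\sigma)\|\le C'_we^{\e n}$ for $0\le n\le kq$. From time $kq$ on, the future is $\zeta^+$, and every sequence with this future is forward tame with a fixed constant.

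(b) Choose $\sigma$ such that $\|A_n(\sigma)\|=e^{o(n)}$, and such that $\Theta(\sigma)$ is typical for Birkhoff's theorem for all the functions $|f\circ T^{q_0}-f|$, $q_0\ge1$. Let $v_j=\sigma_0\cdots\sigma_{j-1}$ and $q=q(v_j)$. By (R3),
\begin{equation}\label{e:closing}
|V_{v_j^\infty}(n)-V_\sigma(n)|\le Ce^{-\chi\min\{n,\,q-n\}},\qquad 0\le n\le q.
\end{equation}
The transfer matrices of $\sigma$ over subintervals of $[0,q]$ are bounded by some $M_q=e^{o(q)}$.

Fix $\delta>0$ with $\Gamma^{2\delta}<e^\e$. On $[\delta q,(1-\delta)q]$ the two potentials differ by at most $Ce^{-\chi\delta q}$. By Duhamel's formula, for large $j$ the transfer matrix of $v_j^\infty$ across this interval has norm at most $2M_q$. Hence
\[
\|\Lambda_{v_j}(E)\|\le2M_q\Gamma^{2\delta q+2}<e^{\e q},
\]
and $v_j$ is tame at $E$ for all large $j$.

Suppose that $\mathrm{sp}(v_j)$ is the same for all large $j$. By Lemma~\ref{l:period}, these potentials have a common period $q_0$. Letting $j\to\infty$ in \eqref{e:closing} gives $|V_\sigma(n+q_0)-V_\sigma(n)|\le2Ce^{-\chi n}$ for $n\ge0$. Then $\int|f\circ T^{q_0}-f|\,d\mu=0$, contrary to the assumption.
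\end{proof}

\subsection{The Invariance Principle}

We use the following theorem of Ledrappier \cite{L}; see also \cite{AV}. Let $S$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\CF$ be a sub-$\sigma$-algebra with $S^{-1}\CF\subset\CF$ whose iterates generate. Let $B$ be an $\CF$-measurable, log-integrable $\SL(2,\R)$ cocycle with zero exponent. Then every measurable family $\fm_\sigma$ of probability measures on $\R\bbP^1$ satisfying $B(\sigma)\fm_\sigma=\fm_{S\sigma}$ almost everywhere is $\CF$-measurable modulo null sets.

Given two words $w,w'$, let $\xi=\cdots ww.w'w'\cdots$ be the heteroclinic sequence joining them. If both words are tame at $E$, define
\begin{equation}\label{e:X}
X=H^u_{w^\infty,\xi}\,\Lambda_w\,(H^u_{w^\infty,\xi})^{-1},\qquad
X'=H^s_{w'^\infty,\xi}\,\Lambda_{w'}\,(H^s_{w'^\infty,\xi})^{-1}.
\end{equation}

\begin{prop}\label{p:relation}
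If $L(E)=0$ and $w,w'$ are tame at $E$, then
\[
\det\big(X^2X'^2-X'^2X^2\big)=0.
\]
\end{prop}

\begin{proof}
\emph{Step 1: invariance almost everywhere.} By the usual compactness argument, there is a measurable family $\fm_\sigma$ with $B_1(\sigma)\fm_\sigma=\fm_{S\sigma}$ almost everywhere. Since $L(E)=0$, almost every $\sigma$ is forward and backward tame.

Let $\tilde\sigma$ be the sequence with the same future as $\sigma$ and with a fixed past. Let $G_M$ be the set of $\sigma$ for which $\tilde\sigma$ is forward tame with constant $M$. This set depends only on the future, and $\nu(G_M)\to1$ as $M\to\infty$. The matrices $h(\sigma)=H^s_{\sigma,\tilde\sigma}$ are bounded on $G_M$.

Let $j=j(\sigma)$ be the first return time to $G_M$. It depends only on the future. By \eqref{e:hol},
\[
\hat B(\sigma):=h(S^j\sigma)B_j(\sigma)h(\sigma)^{-1}=H^s_{S^j\tilde\sigma,\,\widetilde{S^j\sigma}}\,B_j(\tilde\sigma),
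\]
so $\hat B$ also depends only on the future. As a cocycle over the first return map, it is log-integrable by Kac's formula, and its exponent is zero. Apply Ledrappier's theorem with $\CF$ the $\sigma$-algebra of the future. It shows that $h(\sigma)\fm_\sigma$ agrees almost everywhere on $G_M$ with a function of $\sigma^+$.

Let $M\to\infty$, and repeat the argument for $S^{-1}$. We obtain an $S$-invariant set $\CG$ of full measure, consisting of forward and backward tame sequences, on which $B_1(\sigma)\fm_\sigma=\fm_{S\sigma}$ and
\begin{equation}\label{e:su}
H^s_{\sigma,\sigma'}\fm_\sigma=\fm_{\sigma'}\ \text{ if }\sigma^+=\sigma'^+,\qquad
H^u_{\sigma,\sigma'}\fm_\sigma=\fm_{\sigma'}\ \text{ if }\sigma^-=\sigma'^-.
\end{equation}

\emph{Step 2: passage to periodic sequences.} For finite words $v,v'$, the map $\zeta\mapsto\zeta^-v.v'\zeta^+$ sends $\nu$ to an absolutely continuous measure, by \eqref{e:indep}. So we can fix $\zeta$ such that all these countably many sequences lie in $\CG$. For $v,v'\in\{w,w'\}$ put
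\[
x^{v,v'}_{k,l}=\zeta^-v^k.v'^{\,l}\zeta^+ .
\]
By Lemma~\ref{l:words}(a), these sequences are forward and backward tame with a common constant. The holonomies between them therefore converge as the indices tend to infinity.

The sequences $x^{w,w}_{k,l}$ and $x^{w,w}_{k',l'}$ are joined through $x^{w,w}_{k,l'}$ by one unstable and one stable holonomy. Both tend to the identity as $k,l,k',l'\to\infty$. By \eqref{e:su} and compactness, the measures attached to $x^{w,w}_{k,l}$ converge to a probability measure $\fm_w$ as $k,l\to\infty$.

Shifting $x^{w,w}_{k,l}$ by the length of $w$ gives $x^{w,w}_{k+1,l-1}$, and the corresponding matrix tends to $\Lambda_w$. Hence $\Lambda_w\fm_w=\fm_w$. In the same way we get a measure $\fm_{w'}$ invariant under $\Lambda_{w'}$.

Finally, $x^{w,w'}_{k,k}$ has the past of $x^{w,w}_{k,k}$ and the future of $x^{w',w'}_{k,k}$. Letting $k\to\infty$ in \eqref{e:su} yields
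\[
H^u_{w^\infty,\xi}\,\fm_w=H^s_{w'^\infty,\xi}\,\fm_{w'}.
\]
This measure is preserved by both $X$ and $X'$.

\emph{Step 3: a common eigenvector.} If the stabilizer of this measure in $\SL(2,\R)$ is compact, then it is conjugate to a group of rotations, and $X,X'$ have a common eigenvector in $\C^2$. Otherwise the measure is supported on at most two points, and $X^2,X'^2$ fix each of them. In both cases $X^2X'^2-X'^2X^2$ has a nontrivial kernel.
\end{proof}

\subsection{Continuation of the Holonomies in the Energy}

The limits in \eqref{e:X} are only known to exist where the periodic orbits have small exponents. The next lemma removes this restriction. It is the only place where \eqref{e:rbunch} is used.

\begin{lemma}\label{l:continuation}
Let $v$ be a word, and let $\xi$ have the same future as $v^\infty$. There is a meromorphic matrix function $Q$ on $\CU$, real on the real axis and of determinant one, with the following property. Apart from finitely many exceptions, $Q(E)=H^s_{v^\infty,\xi}$ at every $E\in I$ at which $v$ is tame. The same is true for unstable holonomies.
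\end{lemma}

\begin{proof}
Let $q=q(v)$, $g=T^q$, $p=\Theta(v^\infty)$, and $x_l=g^l(\Theta(\xi))$. Then $g(p)=p$, and $d(x_l,p)\le Ce^{-\chi ql}$ by (R3). As the convergence is exponential, $x_l$ lies for large $l$ on the local strong stable manifold $W$ of $p$. This is the invariant $C^r$ manifold associated with the eigenvalues of $Dg(p)$ of modulus less than one \cite[Chapter~5]{Sh}.

Choose coordinates on $W$ with $p=0$, and let $J$ be the derivative of $g|_W$ at $0$. Write $\Lambda=\Lambda_v(z)=A^z_q(0)$. We look for
\[
P(x,z)=\id+P_1(x,z)+\cdots+P_{r-1}(x,z),
\]
where $P_k$ is a matrix of homogeneous polynomials of degree $k$ in $x$, such that
\begin{equation}\label{e:jet}
A_q^z(x)P(x,z)-P(g(x),z)\Lambda=O(|x|^r).
\end{equation}

The terms of degree $k$ in \eqref{e:jet} prescribe $\Lambda P_k(x)-P_k(Jx)\Lambda$ in terms of $P_1,\ldots,P_{k-1}$. The linear map sending $P_k$ to this expression has eigenvalues $\lambda-\vartheta\lambda'$. Here $\lambda,\lambda'$ are eigenvalues of $\Lambda$, and $\vartheta$ is a product of $k$ eigenvalues of $J$. Since $0<|\vartheta|<1$, the map is invertible unless
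\[
(\tr\Lambda_v(z))^2=2+\vartheta+\vartheta^{-1}
\]
for some such $\vartheta$. The left side is a nonconstant polynomial, so this happens for only finitely many $z$.

Thus \eqref{e:jet} has a solution whose coefficients are real rational functions of $z$. Let $b(z)$ be a common denominator. The error in \eqref{e:jet} is then at most $C|b(z)|^{-1}|x|^r$ for $z\in\CU$.

For $l\ge0$ define
\[
Q_l(z)=\lim_{m\to\infty}A^z_{(m-l)q}(x_l)^{-1}P(x_m,z)\Lambda^{m-l}.
\]
By \eqref{e:jet}, consecutive terms differ by at most $C|b(z)|^{-1}\Gamma^{2q(m-l)}e^{-r\chi qm}$. This is summable in $m$ by \eqref{e:rbunch}. So $bQ_l$ is holomorphic on $\CU$, it is real on the real axis, and $\det Q_l=1$. When $b(z)\ne0$, the same estimate gives
\[
Q_l=P(x_l,z)+O(e^{-r\chi ql})=\id+O(e^{-\chi ql})\qquad(l\to\infty).
\]

By definition, $A^z_{lq}(x_0)Q_0=Q_l\Lambda^l$. If $v$ is tame at $E$ and $b(E)\ne0$, then
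\[
A^E_{lq}(x_0)^{-1}\Lambda^l=Q_0\Lambda^{-l}Q_l^{-1}\Lambda^l=Q_0\big(\id+O(e^{(2\e-\chi)ql})\big).
\]
The left side tends to $H^s_{v^\infty,\xi}$, so we may take $Q=Q_0$. For unstable holonomies, use $T^{-q}$ and $A^z_{-q}$ instead.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:positive}]
Let $E_0\in\CZ_f$, and take $w,w'$ as in Lemma~\ref{l:words}(b). By Lemma~\ref{l:continuation}, the matrices in \eqref{e:X} extend to meromorphic functions $X(z),X'(z)$ on $\CU$. They are real on the real axis and have the same traces as $\Lambda_w(z)$ and $\Lambda_{w'}(z)$. Put
\[
\Delta(z)=\det\big(X^2X'^2-X'^2X^2\big).
\]
Both words are tame in a neighborhood of $E_0$. By Proposition~\ref{p:relation}, $\Delta$ vanishes at all but finitely many points of $\CZ_f$ in this neighborhood. So $E_0$ is isolated in $\CZ_f$ unless $\Delta\equiv0$ on the connected set $\CU$.

Suppose $\Delta\equiv0$. Let $E$ be real with $0<|\tr\Lambda_w(E)|<2$, and not a pole. In a basis of two complex conjugate eigenvectors of $X$, we have
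\[
X^2=\begin{pmatrix}e^{i\varphi}&0\\0&e^{-i\varphi}\end{pmatrix},\qquad
X'^2=\begin{pmatrix}\alpha&\beta\\ \bar\beta&\bar\alpha\end{pmatrix},
\]
with $\sin\varphi\neq0$ and $|\alpha|^2-|\beta|^2=1$. Then $|\Delta(E)|=4|\beta|^2\sin^2\varphi$. Hence $\beta=0$ and $|\alpha|=1$, which gives $|\tr\Lambda_{w'}(E)|\le2$.

Such energies are dense in $\mathrm{sp}(w)$, so $\mathrm{sp}(w)\subset\mathrm{sp}(w')$. By symmetry the two spectra are equal. This contradicts the choice of $w$ and $w'$.
\end{proof}

\section{Establishing Localization -- Proof of Theorem~\ref{t:localization}}\label{sec:localization}

Now $f$ is only H\"older. After decreasing $\chi$, the bound (R3) again holds for $|V_\sigma(n)-V_{\sigma'}(n)|$. Let $\rho_\sigma$ be the average of the spectral measures of $H_\sigma$ at $\delta_0$ and $\delta_{-1}$. It is a probability measure on $I$, and every spectral measure of $H_\sigma$ is absolutely continuous with respect to it. Fix $\kappa>0$.

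\subsection{Summable Estimates at a Fixed Energy}

For $n\ge1$ let
\[
g_n(\sigma,z)=\min_{v\in\C^2,\ \|v\|=1}\max\big\{\|B_n^z(\sigma)v\|,\|B^z_{-n}(\sigma)v\|\big\}.
\]
We call $(\sigma,z)$ \emph{$n$-good} if
\[
t_n(\sigma)-t_{-n}(\sigma)\le3\bar\tau n\qquad\text{and}\qquad g_n(\sigma,z)\ge e^{\kappa n}.
\]
For a sequence $u$, write $U_j=(u(t_j),u(t_j-1))$. If $(S^j\sigma,z)$ is $n$-good and $u$ satisfies $H_\sigma u=zu$ at all sites in $[t_{j-n},t_{j+n})$, then
\begin{equation}\label{e:threepoint}
\|U_j\|\le e^{-\kappa n}\max\{\|U_{j-n}\|,\|U_{j+n}\|\}.
\end{equation}

Fix an integer $D\ge2$ so large that
\begin{equation}\label{e:D}
3\bar\tau n\,\Gamma^{3\bar\tau n}\big(Ce^{-\chi(D-1)n}+2e^{-Dn}\big)\le1\quad\text{for all }n\ge1,
\end{equation}
where $C$ is the constant in (R3) for the potentials. \emph{For the rest of this section, $n=2^k$ and $r_k=e^{-Dn}$.}

For $E\in\R$ and $s>0$, let $\CB_k(E,s)$ be the set of $\sigma$ with the following property: there are $\sigma'$ agreeing with $\sigma$ on the indices in $[-Dn,Dn)$, and $z\in\C$ with $|z-E|\le s$, such that $(\sigma',z)$ is not $n$-good. This event depends only on the symbols with index in $[-Dn,Dn)$.

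\begin{lemma}\label{l:summable}
If $E\in I$ and $\bar\tau L(E)>\kappa$, then $\sum_k\nu(\CB_k(E,2r_k))<\infty$.
\end{lemma}

\begin{proof}
Write $\gamma=\bar\tau L(E)$. By Oseledets' theorem, for almost every $\sigma$ there are unit vectors $e_j^\pm$, $j\in\Z$, with
\[
B^E_j(\sigma)e_0^\pm=e^{\pm\gamma j+o(|j|)}e_j^\pm .
\]
Since the cocycle has determinant one, $|\det(e_j^+,e_j^-)|=e^{o(|j|)}$.

Take $j=4Dn$. A unit vector $v=\alpha e_j^++\beta e_j^-$ has $|\alpha|+|\beta|\ge1$, and
\begin{align*}
\|B^E_n(S^j\sigma)v\|&\ge|\det(B^E_n(S^j\sigma)v,e^-_{j+n})|=|\alpha|e^{\gamma n+o(n)},\\
\|B^E_{-n}(S^j\sigma)v\|&\ge|\det(B^E_{-n}(S^j\sigma)v,e^+_{j-n})|=|\beta|e^{\gamma n+o(n)}.
\end{align*}
So $g_n(S^j\sigma,E)\ge e^{\kappa n}+1$ for large $k$. By Birkhoff's theorem, also $t_{j+n}-t_{j-n}\le3\bar\tau n$ for large $k$.

Now change $S^j\sigma$ outside $[-Dn,Dn)$, and change $E$ by at most $2r_k$. By (R3), \eqref{e:D} and telescoping, $B_{\pm n}$ changes by at most $1$ in norm, and so does $g_n$. Hence, almost surely, only finitely many of the events
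\[
F_k=\{\sigma:S^{4Dn}\sigma\in\CB_k(E,2r_k)\}
\]
occur.

The event $F_k$ depends on the symbols with index in $[3Dn,5Dn)$, and these intervals are disjoint for different $k$. By \eqref{e:indep},
\[
\nu\Big(\bigcap_{k=k_0}^{k_1}F_k^c\Big)\le\prod_{k=k_0}^{k_1}\big(1-C^{-1}\nu(F_k)\big).
\]
If $\sum\nu(F_k)$ diverged, infinitely many $F_k$ would occur almost surely. So the series converges, and the lemma follows from the invariance of $\nu$.
\end{proof}

\subsection{Bounding the Green Function}

Let $K\ge4D$ be a multiple of $8$, and let $R\ge0$ be an integer. For real $y$, define the \emph{test at scale $k$} to be the event
\[
\CT_k(y)=\big\{\sigma:S^{\pm(R+ln)}\sigma\notin\CB_k(y,r_k)\text{ for all integers }K\le l\le K^2\big\}.
\]
It involves only symbols with index outside the window
\[
W_k=\big[-R-\tfrac34Kn,\ R+\tfrac34Kn\big).
\]
Put $\eta_k=r_k^2$, and let
\[
h_k(\sigma,y)=\frac1{2\pi}\sum_{x\in\{-1,0\}}\operator{Im}\langle\delta_x,(H_\sigma-y-i\eta_k)^{-1}\delta_x\rangle .
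\]
As a function of $y$, this is the density of the convolution of $\rho_\sigma$ with the Cauchy distribution of scale $\eta_k$.

The next lemma shows that, once the previous test is passed, $h_k$ is essentially determined by the symbols in the window.

\begin{lemma}\label{l:green}
There is $K_0$, independent of $R$ and $k$, such that the following holds for $K\ge K_0$ and $k\ge1$. Suppose $\sigma\in\CT_{k-1}(y')$, $|y-y'|\le r_{k-1}/2$, and $\sigma'$ agrees with $\sigma$ on $W_k$. Then
\begin{equation}\label{e:green}
|h_k(\sigma,y)-h_k(\sigma',y)|\le e^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z=y+i\eta_k$, so that $|z-y'|\le r_{k-1}$. Then $(S^{\pm(R+ln/2)}\sigma,z)$ is $(n/2)$-good for $K\le l\le K^2$.

Fix $x\in\{-1,0\}$, and let $u=(H_\sigma-z)^{-1}\delta_x$. Then $\|u\|\le\eta_k^{-1}$, and $u$ solves the eigenvalue equation at all sites other than $x$. Put $c=R+\frac58Kn$, which corresponds to $l=\frac54K$. Applying \eqref{e:threepoint} $K/4$ times gives
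\[
\|U_{\pm c}\|\le\eta_k^{-1}e^{-\kappa Kn/8}.
\]

Let $\tilde u$ be the restriction of $u$ to $[t_{-c},t_c)$, extended by zero. Then
\[
\|(H_\sigma-z)\tilde u-\delta_x\|\le\|U_c\|+\|U_{-c}\|.
\]
On the support of $\tilde u$, we have $|V_\sigma-V_{\sigma'}|\le Ce^{-\chi Kn/8}$ by (R3). Therefore
\[
\|(H_{\sigma'}-z)^{-1}\delta_x-\tilde u\|\le\eta_k^{-2}\big(2e^{-\kappa Kn/8}+Ce^{-\chi Kn/8}\big).
\]
Since $\eta_k^{-2}=e^{4Dn}$, the right side is at most $e^{-n}$ when $K$ is large. As $\tilde u(x)=u(x)$, this proves \eqref{e:green}.
\end{proof}

\subsection{Elimination of Resonances}

\begin{prop}\label{p:resonances}
Let $K\ge K_0$. For $\nu$-almost every $\sigma$ and $\rho_\sigma$-almost every $E$ with $\bar\tau L(E)>\kappa$, there is $R\ge0$ such that
\begin{equation}\label{e:allgood}
(S^{\pm(R+ln)}\sigma,E)\text{ is $n$-good for all large $k$ and all }K\le l\le K^2.
\end{equation}
\end{prop}

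\begin{proof}
\emph{Step 1: revealing the energy gradually.} Let $(\sigma,E)$ have distribution $\nu(d\sigma)\rho_\sigma(dE)$. Let $Y_1,Y_2,\ldots$ be standard Cauchy variables, independent of each other and of $(\sigma,E)$. We write $\bbP$ and $\bbE$ for probability and expectation on this space. Define
\[
E_k=E+\sum_{m\ge k}(\eta_m-\eta_{m+1})Y_m .
\]
Then $E_k-E$ is a Cauchy variable of scale $\eta_k$. Consequently:
\begin{itemize}
\item[(A)] The pair $(\sigma,E_k)$ has distribution $h_k(\sigma,y)\,\nu(d\sigma)\,dy$, and it is independent of the vector $(E_m-E_k)_{m<k}$.
\item[(B)] We have $\bbP(|E_k-E|>r_k/4)\le Cr_k$. So almost surely $|E_k-E|\le r_k/4$ for all large $k$.
\end{itemize}

Put $p_k(y)=\nu(\CB_k(y,r_k))$. Fix $\theta>0$ and $k_0\ge1$. For $k\ge k_0$, let $\CC_k$ be the event that
\begin{gather*}
\dist(E_m,I)\le1\quad\text{and}\quad|E_m-E_{m'}|\le r_m/2\quad\text{for }k_0\le m\le m'\le k,\\
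\text{and}\qquad\sum_{m=k_0}^kp_m(E_m)\le\theta .
\end{gather*}
These events decrease in $k$, and $\CC_k$ depends only on $E_{k_0},\ldots,E_k$. Let $\CC$ be their intersection. By construction,
\begin{equation}\label{e:stopping}
\sum_{k\ge k_0}1_{\CC_k}\,p_k(E_k)\le\theta\quad\text{everywhere}.
\end{equation}
If $|E_m-E|\le r_m$, then $p_m(E_m)\le\nu(\CB_m(E,2r_m))$. So (B) and Lemma~\ref{l:summable} give
\begin{equation}\label{e:control}
\lim_{k_0\to\infty}\bbP\big(\{\bar\tau L(E)>\kappa\}\setminus\CC\big)=0.
\end{equation}

\emph{Step 2: the initial scale.} The resolvent entries at $y+i\eta_{k_0}$ are continuous functions of the potential and of $y$. They are thus uniformly continuous on the compact set
\[
[-\|f\|_\infty,\|f\|_\infty]^\Z\times\{y:\dist(y,I)\le1\}.
\]
By (R3) we can therefore choose $R=R(k_0)$ so large that \eqref{e:green} holds at $k=k_0$ for all such $y$ and for \emph{all} $\sigma,\sigma'$ agreeing on $W_{k_0}$.

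\emph{Step 3: the first failed test.} For $k\ge k_0$, let $\CF_k$ be the event that $\sigma\notin\CT_k(E_k)$, while $\sigma\in\CT_m(E_m)$ for $k_0\le m<k$. We claim that
\begin{equation}\label{e:onestep}
\bbP(\CC_k\cap\CF_k)\le C'e^{-n}+2CK^2\,\bbE\big[1_{\CC_k}\,p_k(E_k)\big],
\end{equation}
where $C$ is the constant in \eqref{e:indep} and $C'=|I|+2$.

Fix values of $E_{k_0},\ldots,E_k$ for which $\CC_k$ holds, and write $y=E_k$. Let $\underline h(\sigma)$ be the infimum of $h_k(\sigma',y)$ over all $\sigma'$ that agree with $\sigma$ on $W_k$. For $\sigma$ in the corresponding section $F$ of $\CF_k$, we have
\[
h_k(\sigma,y)\le\underline h(\sigma)+e^{-n}.
\]
This follows from Step 2 if $k=k_0$, and from Lemma~\ref{l:green} if $k>k_0$.

The function $\underline h$ depends only on the symbols in $W_k$. The complement of $\CT_k(y)$ is a union of at most $2K^2$ events of measure $p_k(y)$. Each of them depends only on symbols on one side of $W_k$. By \eqref{e:indep},
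\[
\int_Fh_k(\sigma,y)\,d\nu\le e^{-n}+2CK^2p_k(y)\int\underline h\,d\nu
\le e^{-n}+2CK^2p_k(y)\int h_k(\sigma,y)\,d\nu .
\]
Integrate this over $y$ and over the differences $E_m-E_k$, restricted to $\CC_k$. By (A), the result is \eqref{e:onestep}.

\emph{Step 4: conclusion.} Summing \eqref{e:onestep} and using \eqref{e:stopping}, we get
\[
\bbP\Big(\CC\cap\bigcup_{k\ge k_0}\CF_k\Big)\le C'\sum_{k\ge k_0}e^{-2^k}+2CK^2\theta .
\]
Suppose $\CC$ occurs and no $\CF_k$ does. Then all the tests $\CT_k(E_k)$, $k\ge k_0$, are passed. Moreover $|E-E_k|\le r_k/2$, since $E_m\to E$ almost surely. So \eqref{e:allgood} holds with $R=R(k_0)$.

Let $k_0\to\infty$ and use \eqref{e:control}. The probability that $\bar\tau L(E)>\kappa$ while \eqref{e:allgood} fails for every $R$ is then at most $2CK^2\theta$. Since $\theta$ is arbitrary, this probability is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:localization}]
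Take $\sigma$ with $t_j/j\to\bar\tau$ as $|j|\to\infty$, for which Proposition~\ref{p:resonances} holds for all rational $\kappa>0$ and all admissible $K$. By Schnol's theorem \cite{DF}, for $\rho_\sigma$-almost every $E$ there is a nonzero solution of $H_\sigma u=Eu$ with $|u(m)|\le C(1+|m|)$.

Consider an energy with $\bar\tau L(E)>\kappa$ for which \eqref{e:allgood} holds, and any such solution $u$. Then $\|U_j\|\le C(1+|j|)$, where constants may now depend on $\sigma$, $u$, $K$, and $R$. Let $K^2/5\le l\le K^2/2$. For large $k$ we may apply \eqref{e:threepoint} $l-K$ times, which gives
\[
\|U_{R+ln}\|\le Cn\,e^{-\kappa(l-K)n}.
\]
The interval $[t_{R+ln},t_{R+(l+1)n}]$ has length at most $3\bar\tau n$. Hence for $m$ in this interval,
\[
\|(u(m),u(m-1))\|\le Cn\,\Gamma^{3\bar\tau n}e^{-\kappa(l-K)n},\qquad m\le(\bar\tau+o(1))(l+1)n .
\]
As $k$ and $l$ vary, these intervals cover all large integers. Thus, for large $K$,
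\[
\limsup_{m\to\infty}\frac1m\log\|(u(m),u(m-1))\|\le-\min_{K^2/5\le l\le K^2/2}\frac{\kappa(l-K)-3\bar\tau\log\Gamma}{\bar\tau(l+1)} .
\]
The right side tends to $-\kappa/\bar\tau$ as $K\to\infty$. The same bound holds at $-\infty$.

Letting $\kappa$ increase to $\bar\tau L(E)$, we conclude that $\rho_\sigma$-almost every $E$ with $L(E)>0$ is an eigenvalue whose eigenfunction decays at least at the rate $L(E)$. So $\rho_\sigma$ is pure point on $\{L>0\}$. Every eigenvalue has positive $\rho_\sigma$-measure, so the bound applies to all eigenfunctions with $L(E)>0$.

By a theorem of Craig and Simon \cite{CrS}, for almost every $\omega$ we have
\[
\limsup_{|m|\to\infty}\frac1{|m|}\log\|A^E_m(\omega)\|\le L(E)\quad\text{for all }E.
\]
Since the transfer matrices have determinant one, no solution decays faster than at the rate $L(E)$. This gives \eqref{e:rate}. All these statements are $T$-invariant, so by (R1) they hold for $\mu$-almost every $\omega$.
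\end{proof}

\section{Applications -- Proof of Theorem~\ref{t:main} and of Corollaries~\ref{c:volume} and~\ref{c:standard}}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Periodic operators have no eigenvalues, so (a) and (b) exclude each other. Suppose (a) fails. Proposition~\ref{p:coding} provides a renewal coding, and \eqref{e:rbunch} holds for large $r$. By Theorem~\ref{t:positive}, $\CZ_f$ is discrete and therefore countable.

A fixed energy is almost surely not an eigenvalue \cite{DF}. So almost surely $\CZ_f$ has zero spectral measure. Theorem~\ref{t:localization} applies to all other energies and gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:volume}]
By Pesin's theory \cite{P}, the set where no exponent vanishes is, up to a null set, a countable union of ergodic components of positive volume. The normalized volume $\mu$ on each component is a hyperbolic SRB measure.

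Suppose $f\circ T^q=f$ holds $\mu$-almost everywhere. Then $f$ is almost everywhere constant on each of the finitely many ergodic components of $T^q$. This would give a level set of positive volume. Hence alternative (b) of Theorem~\ref{t:main} holds on every component.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:standard}]
The standard map preserves area, so its two exponents have sum zero. The first statement is thus a case of Corollary~\ref{c:volume}.

Now let $\mu$ be an ergodic measure of maximal entropy, and assume this entropy is positive. Then $\mu$ is an equilibrium state of $\phi=0$, it has no atoms, and it is hyperbolic by Ruelle's inequality. Orbits of $T$ have the form $(x_n,x_{n-1})$. If $\cos2\pi x_n$ is periodic in $n$, then $x_n$ takes finitely many values in $\R/\Z$, and the orbit is finite. Since $\mu$ has no atoms, the potentials are not periodic, and Theorem~\ref{t:main} applies.
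\end{proof}

\end{document}
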